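\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hp}{H_{\perp}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{On the value distribution of Hecke--Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the values of individual Hecke--Maass forms on compact arithmetic quotients of products of hyperbolic planes, with no unproved hypothesis and no averaging over the spectrum. On surfaces, no variance is lost at high energy, every limiting value distribution has the first four moments of the standard Gaussian, and mass equidistributes in most balls of any radius much larger than the wavelength. On a fixed quotient of a product of $d$ planes, the forms with one large spectral parameter satisfy
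$$\limsup_j d_{TV}(\phi_j(X),Z)\le \frac{2}{\sqrt d}.$$
\end{abstract}

\maketitle

\section{Introduction}

Choose a point $X$ uniformly on a compact manifold, and evaluate an eigenfunction $\phi$ of the Laplacian there, normalized by $\E\phi(X)^2=1$. Berry's random wave model \cite{berry} predicts that when the geodesic flow is chaotic and the eigenvalue $-\lambda$ is large, $\phi(X)$ is close in law to a standard Gaussian $Z$. Hejhal and Rackner \cite{hr} tested this prediction on Maass forms and stated it as a conjecture. Meckes \cite{meckes} proved that on any closed Riemannian manifold
\begin{equation}\label{meckes}
d_{TV}(\phi(X),Z)\le\frac2\lambda\,\E\big|\|\nabla\phi(X)\|^2-\lambda\big|.
\end{equation}
She applied this to spheres and tori of growing dimension, and raised the possibility of using it on a fixed manifold as $\lambda\to\infty$.

Doing so calls for fourth-order information about a single eigenfunction, and even second-order information is hard to obtain. Quantum unique ergodicity allows $\phi^2$ to pile up on a well-spread set of tiny measure, in which case $\phi(X)$ would tend to zero in probability. This paper overcomes both difficulties in the arithmetic case.

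Let $F$ be a totally real field of degree $d$, and let $\mathcal O$ be a maximal order in a quaternion division algebra over $F$ which is split at every real place. The units of $\mathcal O$ of totally positive reduced norm give an irreducible cocompact lattice $\Gamma<PSL_2(\R)^d$. Put $M=\Gamma\backslash\HH^d$. A \emph{Hecke--Maass form} is a real, nonconstant, normalized joint eigenfunction of the Hecke operators and of the $d$ partial Laplacians. The eigenvalues of the latter are written $-\lambda_1,\dots,-\lambda_d$. For $d=1$, $M$ is a compact arithmetic surface, and our first result is the following.

\begin{thm}\label{moments}
Let $d=1$, and let $\phi_j$ be any sequence of Hecke--Maass forms with eigenvalues $-\lambda^{(j)}\to-\infty$. The variables $\phi_j(X)^2$ are uniformly integrable, and every subsequential limit in law $W$ of $\phi_j(X)$ satisfies
$$\E W=0,\qquad \E W^2=1,\qquad \E W^3=0,\qquad \E W^4=3.$$
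More generally, consider the random fields $x\mapsto\phi_j(\exp_X(x/\sqrt{\lambda^{(j)}}))$ on $\R^2$, defined using a uniformly random frame at $X$. Every limit of their finite-dimensional distributions has the same moments up to order four as Berry's wave, the centered Gaussian field with covariance $J_0(|x-y|)$.
\end{thm}

In particular, H\"older's inequality and Fatou's lemma give
$$\liminf_j\E|\phi_j(X)|\ge 1/\sqrt3,\qquad \liminf_j\E\phi_j(X)^4\ge3.$$
The theorem does not assert that $W$ is Gaussian, which remains open. Nor does it give an upper bound for $\E\phi_j(X)^4$, to which very rare peaks might contribute.

\medskip

The closest earlier results concern the modular surface and its congruence covers. Watson \cite{watson} proved that the third moment tends to zero; see \cite{wz} for recent work on cubic moments on general surfaces. Buttcane and Khan \cite{bk} proved that the fourth moment tends to $3$, assuming the generalized Lindel\"of hypothesis. Humphries and Khan \cite{hk} obtained this unconditionally for dihedral forms. For general forms, Ki \cite{ki} proved $\|\phi\|_4\ll_\epsilon\lambda^\epsilon$. To our knowledge, it was not known unconditionally on any arithmetic surface that the $L^1$ norms of all Hecke--Maass forms are bounded below. Local limits as in Theorem \ref{moments} are studied in \cite{ablm,ing}.

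\medskip

The paper is arranged as follows. Section \ref{main} proves the main technical result, an equidistribution theorem at the scale of the wavelength. Its arithmetic input is a bound for the mass of a Hecke eigenfunction on a thin union of tubes, proved in Section \ref{thin}. Section \ref{plane} shows that for stationary waves in the plane, a non-random covariance with bounded spectral density forces Gaussian moments up to order four. Section \ref{apps} deduces Theorem \ref{moments} and the two theorems below. An $L^6$ estimate is left to the appendix.

The first of these theorems concerns small balls, which are taken in the universal cover.

\begin{thm}\label{balls}
In the setting of Theorem \ref{moments}, let $\delta_j\le1$ satisfy $\delta_j\sqrt{\lambda^{(j)}}\to\infty$. Then
$$\E\Big|\avg_{B(X,\delta_j)}\phi_j^2-1\Big|\to0.$$
\end{thm}

The condition on $\delta_j$ is sharp. When $\delta_j\sqrt{\lambda^{(j)}}$ stays bounded, the local averages have non-constant limits, by Theorem \ref{moments}. For balls of fixed radius the statement follows from Lindenstrauss's theorem \cite{lin2}. On the modular surface, Humphries \cite{hum} treated radii $\lambda^{-1/2+\epsilon}$ under the generalized Lindel\"of hypothesis, and \cite{hk} treats dihedral forms unconditionally.

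In higher dimension, four moments are enough to apply \eqref{meckes}.

\begin{thm}\label{tv}
Let $d\ge1$, and let $\phi_j$ be any sequence of Hecke--Maass forms on $M$ for which $\lambda_1\to\infty$ while $\lambda_2,\dots,\lambda_d$ stay bounded. Then
$$\limsup_j d_{TV}(\phi_j(X),Z)\le\frac2{\sqrt d}.$$
\end{thm}

Such sequences exist by the min-max principle, applied to functions on a small product of discs with a fixed profile in the last $d-1$ variables. Thus, for any prescribed accuracy, there is a fixed compact locally symmetric space on which every form in this regime is eventually Gaussian to that accuracy. We do not treat sequences in which several of the $\lambda_i$ are unbounded.

Several ideas in the proofs come from earlier work. The amplifier is that of Iwaniec and Sarnak \cite{is}, and Hecke operators were used to bound the mass of single tubes by Bourgain and Lindenstrauss \cite{bl}. Here we discard the signs in the amplifier and estimate the resulting positive operator spectrally. This handles unions of tubes of almost arbitrary shape. The passage from tubes to values follows the bilinear method of H\"ormander \cite{hor} and C\'ordoba \cite{cor}, developed for eigenfunctions in \cite{bou,bs}. We combine it with Sobolev norms in the style of Bernstein and Reznikov \cite{br} and a velocity averaging argument \cite{glps}. The identity in Section \ref{plane} is a stationary relative of the bilinear identity of Ozawa and Tsutsumi \cite{ot}.

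\subsection{Notation and conventions}

Write $G=PSL_2(\R)^d=G_1\times G'$, where $G_1$ is the first factor, and let $\g'$ be the Lie algebra of $G'$. The space $Y=\Gamma\backslash G$ carries its invariant probability measure $dg$, and $|E|$ is the measure of a set $E$. Right translation by $h$ is denoted $R(h)$. Elements of the Lie algebra act as left-invariant vector fields. Implied constants never depend on $j$ or on the scales $\theta$ and $N$ below. The positive exponent $\epsilon$ may decrease from line to line.

We let $G_1$ act on the unit disc. Let $H$ and $\Hp$ generate the unit speed translations along the real and imaginary axes, and let $V$ generate the rotations $k_\beta$. Then
\begin{equation}\label{rot}
\Ad(k_\beta)H=\cos\beta\, H+\sin\beta\,\Hp .
\end{equation}
For small $\theta>0$ define the tubes
$$\T_1=\{\exp(sH+x\Hp+yV):|s|\le1,\ |x|,|y|\le\theta\},\qquad \T=\T_1\times\mathcal B,$$
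where $\mathcal B$ is a fixed compact symmetric neighborhood of the identity in $G'$. They are symmetric, and each fixed power $\T^k$ has Haar measure $\asymp\theta^2$. A bump function in the coordinates $(s,x/\theta,y/\theta)$ gives a smooth symmetric probability density $\kappa$ supported in $\T$. If $\D$ is a monomial in $H,\Hp,V$ and $\g'$ with $n$ factors equal to $\Hp$ or $V$, then
\begin{equation}\label{kappa}
\|\D R(\kappa)\|_{L^p\to L^p}\lesssim\theta^{-n}\qquad(1\le p\le\infty).
\end{equation}

We use only primes $\p$ of $F$ which have a totally positive generator and at which the quaternion algebra splits. If $\p$ has norm $q$, the Hecke operator $T_\p$ on $L^2(Y)$ is $q^{-1/2}$ times the sum over the $q+1$ neighbors in the Hecke tree. Put $T_{\p^2}=T_\p^2-1$. These operators are self-adjoint, have nonnegative kernels, and commute with each other and with $R(G)$. A \emph{Hecke eigenfunction} is a joint eigenfunction of the $T_\p$ in $L^2(Y)$.

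\section{The main result}\label{main}

Fix a sequence $\phi=\phi_j$ as in Theorem \ref{tv}, and write $\lambda_1=\frac14+r^2$. Under right translation, $\phi$ generates an irreducible representation $\pi\otimes\pi'$ of $G_1\times G'$. Every vector in it is a Hecke eigenfunction. We realize $\pi$ on $L^2(S^1,db/2\pi)$ by
$$\pi(h)v(b)=P(h0,b)^{\frac12+ir}v(h^{-1}b),\qquad P(z,b)=\frac{1-|z|^2}{|z-e^{ib}|^2}.$$
Then
\begin{equation}\label{lie}
Hv=(\tfrac12+ir)\cos b\;v+\sin b\;v',\qquad \Hp v=(\tfrac12+ir)\sin b\;v-\cos b\;v'.
\end{equation}
Let $w=w_j$ be a unit vector in $\pi'$ whose derivatives of each order are bounded uniformly in $j$. For $d=1$ take $w=1$. Write $\psi_v\in L^2(Y)$ for the function corresponding to $v\otimes w$.

To a smooth kernel $A(b,b')=\sum_i v_i(b)\overline{\tilde v_i(b')}$, viewed as an operator on $L^2(S^1)$, attach the function
$$Q_A=\sum_i\psi_{v_i}\overline{\psi_{\tilde v_i}}.$$
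For $h\in G_1$ we have $R(h)Q_A=Q_{hA}$, where $hA=\pi(h)A\pi(h)^{-1}$. The singular value decomposition gives
\begin{equation}\label{trace}
\int_E|Q_A|\le\|A\|_{\rm tr}\sup_{\|v\|=1}\int_E|\psi_v|^2 .
\end{equation}
Suppose that $A$ is supported where $b\in I$ and $|b-b'|\lesssim1/N$, for an arc $I$ with $|I|\gtrsim1/N$, and that $|\partial^\alpha A|\lesssim_\alpha N^{|\alpha|}$. Cutting the support into squares of side $1/N$ and expanding in Fourier series on each shows that
\begin{equation}\label{trace2}
\|A\|_{\rm tr}\lesssim|I|.
\end{equation}

Fix an even $\omega\in C_c^\infty(-1,1)$ which equals $1$ near $0$, and fix integers $m,m'$. Put $e_m(b)=e^{imb}$ and
$$A_N(b,b')=\omega\big(N|e^{ib}-e^{ib'}|\big)\,e_m(b)\overline{e_{m'}(b')},\qquad S_N=Q_{A_N}.$$
For fixed $N$ and large $r$, the function $S_N$ is essentially an average of $\psi_{e_m}\overline{\psi_{e_{m'}}}$ over a disc whose radius is $N$ wavelengths.

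\begin{thm}\label{micro}
There is an $\epsilon>0$ such that for every $N\ge1$,
$$\limsup_j\|S_N-\delta_{mm'}\|_{L^1(Y)}\lesssim N^{-\epsilon}.$$
\end{thm}

The proof uses the following estimate, which is established in Section \ref{thin}.

\begin{thm}\label{sparse}
There is an $\epsilon>0$ with the following property. If $\psi\in L^2(Y)$ is a Hecke eigenfunction of norm one and $E\subset Y$ satisfies $|E\T|\le C\theta^{2/3}$, then
$$\int_E|\psi|^2\lesssim_C\theta^\epsilon .$$
The implied constant does not depend on $\psi$ or $E$.
\end{thm}

We compare $S_N$ with $S_{2N}$ for all $1\le N\le r$. Set
$$t=r/N,\qquad D=\min(N,t),\qquad\theta=D^{-19/20},$$
and suppose that $D$ is large. Both $\theta N$ and $\theta t$ are at least $D^{1/20}$. Equality holds for the first if $N\le\sqrt r$, and for the second if $N\ge\sqrt r$.

Write $A\in\K$ if
$$A(b,b')=\theta^{-1}a\big(b/\theta,\,N(b-b')\big)$$
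with $a$ in a bounded subset of $C_c^\infty(\R\times(\R\setminus\{0\}))$ that is independent of $j$ and $N$. By \eqref{trace2}, such kernels have bounded trace norm. Substitution into \eqref{lie} shows that for $A\in\K$,
\begin{equation}\label{class}
HA\in\theta t\,\K,\qquad \Hp A-it\,\ell A\in\theta^{-1}\K,\qquad\text{where }\ell=N(\sin b-\sin b').
\end{equation}
Since $|\ell|\asymp1$ on the support of $A$, both $\ell A$ and $A/\ell$ belong to $\K$.

\begin{lemma}\label{local}
There is a function $\Xi\ge0$ on $Y$ with $\int_Y\sup_{h\in\T^4}\Xi(gh)\,dg\lesssim1$ such that, for $A\in\K$,
$$\avg_{h\in\T_1}|Q_A(gh)|^2\lesssim D^{1/10}\,\Xi(g)^2 .$$
\end{lemma}

\begin{proof}
Let $\rho(b)=(1+\theta^{-2}\sin^2(b/2))^{1/2}$, and put
$$\Lambda_0v=\rho^2v,\qquad\Lambda_1v=(\theta r)^{-1}\rho v',\qquad\|v\|_\theta^2=\|\Lambda_0v\|^2+\|\Lambda_1v\|^2.$$
Define
$$\Xi(g)=\frac1{\theta^2r}\sup_{v\in C^\infty(S^1)}\frac{|\psi_v(g)|^2}{\|v\|_\theta^2}.$$
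We have
\begin{equation}\label{dlog}
\partial_b\log P(z,b)=-\frac{2\,\Im(\bar ze^{ib})}{|z-e^{ib}|^2}.
\end{equation}
For $h\in\T_1^4$ and $z=h0$, this is $O(\theta\rho(b))$. Also $\rho(h^{-1}b)\asymp\rho(b)$. Hence $\|\pi(h)v\|_\theta\asymp\|v\|_\theta$, and so $\Xi(gh)\asymp\Xi(g)$.

Let $\Psi_g$ be the distribution $v\mapsto\psi_v(g)$. Since $\|\rho(v+v'/\theta r)\|^2\le2\|v\|_\theta^2$,
$$\theta^2r\,\Xi(g)\le2\big\|\rho^{-1}(1-\partial_b/\theta r)^{-1}\Psi_g\big\|_{L^2(S^1)}^2 .$$
The functions $\psi_{e_n}$ are orthonormal. The integral of the right side over $Y$ is therefore
$$2\int\rho^{-2}\,\frac{db}{2\pi}\ \sum_n\Big(1+\frac{n^2}{\theta^2r^2}\Big)^{-1}\lesssim\theta^2r.$$
The same holds with $w$ replaced by any of its derivatives. Sobolev's inequality on $G'$ now gives the first assertion.

By the Riesz representation theorem, every smooth kernel $O$ satisfies
\begin{equation}\label{riesz}
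|Q_O(g)|\le\theta^2r\,\Xi(g)\sum_{i,k\in\{0,1\}}\|\Lambda_iO\Lambda_k^*\|_{\rm op}.
\end{equation}
Suppose first that $N\ge\sqrt r$. The kernel of $\Lambda_iA\Lambda_k^*$ is $O(\theta^{-1})$, because $N\le\theta r$. By Schur's test its norm is $O(1/\theta N)$. Thus $|Q_A|\lesssim\theta t\,\Xi=D^{1/20}\Xi$, which suffices.

Now let $N\le\sqrt r$. For $\varphi\in L^2(\T_1)$ put $O=\int\varphi(h)\,hA\,dh$. We claim that
\begin{equation}\label{hs}
\|\Lambda_iO\Lambda_k^*\|_{HS}\lesssim(N/r)\|\varphi\|_2 .
\end{equation}
Given this, \eqref{riesz} and duality yield $\int_{\T_1}|Q_A(gh)|^2dh\lesssim\theta^4N^2\,\Xi(g)^2$. This is the desired bound, since $\theta N=D^{1/20}$.

By \eqref{dlog}, the kernel of $\Lambda_i(hA)\Lambda_k^*$ is
$$e^{ir(\log P(h0,b)-\log P(h0,b'))}\,a_h(b,b'),$$
where $a_h$ is supported in $\{|b|\lesssim\theta,\ |b-b'|\asymp1/N\}$ and $|\partial^\alpha a_h|\lesssim\theta^{-1}N^{|\alpha|}$. Let $I(h,\tilde h)$ be the Hilbert--Schmidt inner product of two of these kernels. By Schur's test, \eqref{hs} follows from
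\begin{equation}\label{schur}
\sup_h\int_{\T_1}|I(h,\tilde h)|\,d\tilde h\lesssim N^2/r^2 .
\end{equation}

Change variables by $h$ in both $b$ and $b'$. The phase in $I$ becomes $\pm r(\log P(z,b)-\log P(z,b'))$ with $z=h^{-1}\tilde h0$. The amplitude has the same form as before and has size $\theta^{-2}$. Cut its support smoothly into $O(\theta N)$ squares of side $c/N$, with $c$ small. For the square centered at $(b_0,b_0')$, put
$$\nu(z)=\max\big(|\Im(\bar ze^{ib_0})|,\ |\Im(\bar ze^{ib_0'})|\big).$$
These two linear forms in $z$ have determinant $\asymp1/N$. Hence $\nu(z)\gtrsim|z|/N$, and the set $\{\nu\le s\}$ has area $O(Ns^2)$.

By \eqref{dlog}, one of the two first derivatives of the phase has size at least a constant times $r\nu(z)$ throughout the square. All higher derivatives are $O(r|z|)=O(rN\nu(z))$. Integration by parts bounds the contribution of the square by
$$C\,\theta^{-2}N^{-2}\big(1+r\nu(z)/N\big)^{-3}.$$
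The integral of the last factor in $z$ is $O(N^3/r^2)$. For given $z$, the remaining rotation parameter of $\tilde h$ lies in an interval of length $O(\theta)$. The left side of \eqref{schur} is therefore
$$\lesssim\theta N\cdot\theta^{-2}N^{-2}\cdot N^3r^{-2}\cdot\theta=N^2/r^2.\qedhere$$
\end{proof}

\begin{lemma}\label{dyadic}
For $1\le N\le r$, we have $\|S_N-S_{2N}\|_1\lesssim\min(N,r/N)^{-\epsilon}$.
\end{lemma}

\begin{proof}
For bounded $D$ this follows from \eqref{trace} and \eqref{trace2}, so let $D$ be large. Choose a bump function $\omega_1$ of integral one, and put
$$A=\theta^{-1}\omega_1(b/\theta)(A_N-A_{2N})\in\K.$$
Then $S_N-S_{2N}=\Pi Q_A$, where
$$\Pi=\int_0^{2\pi}e^{i(m-m')\beta}R(k_\beta)\,d\beta.$$

Let $E=\{\Xi>\theta^{-2/3}\}$. By Lemma \ref{local}, $|E\T^4|\lesssim\theta^{2/3}$. For every $A'\in\K$, Theorem \ref{sparse} and \eqref{trace} give
\begin{equation}\label{heavy}
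\int_{E\T^3}|Q_{A'}|\lesssim\theta^\epsilon .
\end{equation}
Averaging over $\T_1$ and using Lemma \ref{local} again,
\begin{equation}\label{light}
\int_{Y\setminus E\T}|Q_{A'}|^2\lesssim D^{1/10}\int_{Y\setminus E}\Xi^2\lesssim D^{1/10}\theta^{-2/3}=:\mathcal M^2 .
\end{equation}

The function $\chi=1-R(\kappa)1_{E\T^2}$ equals $0$ on $E\T$ and $1$ outside $E\T^3$. Its derivatives are controlled by \eqref{kappa}, and they vanish almost everywhere on $E\T$. Put
$$u=\chi\,Q_{A/i\ell},\qquad y=t^{-1}\Hp u .$$
By \eqref{class}, $y=\chi Q_A+O(1/\theta t)$ in $L^1$. With \eqref{heavy}, this gives
\begin{equation}\label{approx}
\|y-Q_A\|_1\lesssim D^{-\epsilon}.
\end{equation}
By \eqref{class} and \eqref{light},
$$\|u\|_2+\|y\|_2\lesssim\mathcal M,\qquad\|Hu\|_2+\|Hy\|_2\lesssim\theta t\,\mathcal M.$$

Write $k=k_\beta$. By \eqref{rot}, $t\sin\beta\;y=R(k)HR(k)^{-1}u-\cos\beta\,Hu$. Pairing with $R(k)y$ gives
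$$t\sin\beta\,\langle y,R(k)y\rangle=-\langle R(k)^{-1}u,Hy\rangle-\cos\beta\,\langle Hu,R(k)y\rangle .$$
Hence $|\langle y,R(k_\beta)y\rangle|\lesssim\mathcal M^2\min(1,\theta/|\sin\beta|)$, and so
$$\|\Pi y\|_2^2\lesssim\mathcal M^2\,\theta\log(1/\theta)\lesssim D^{-13/60}\log D.$$
Together with \eqref{approx}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{micro}]
We first show that $S_N\to\delta_{mm'}$ weakly for fixed $N$. The construction of the microlocal lift \cite{lin1,sv} uses only the action of $G_1$. Along a subsequence, it provides a probability measure $\mu$ on $Y$ with the following properties. It is invariant under $\exp(\R H)$. It is the weak limit of $|\psi_{v_j}|^2dg$ for some unit vectors $v_j$. Finally, for smooth $\varphi$ and trigonometric polynomials $v,\tilde v$,
$$\int\varphi\,\psi_v\overline{\psi_{\tilde v}}\,dg\to\int_0^{2\pi}v(\beta)\overline{\tilde v(\beta)}\int\varphi(gk_{-\beta})\,d\mu(g)\,\frac{d\beta}{2\pi}.$$

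Theorem \ref{sparse} gives $\mu(g\T)\lesssim\theta^\epsilon$ for all $g$ and $\theta$. So almost every ergodic component of $\mu$ has positive entropy. By Lindenstrauss \cite[Theorems 1.1 and 8.1]{lin2}, an $\exp(\R H)$-invariant limit of the mass measures of eigenfunctions of $T_\p$ with this property is $G_1$-invariant. Since $\Gamma$ is irreducible, $\mu=dg$. Now
\begin{equation}\label{series}
S_N=\sum_n\gamma_n\psi_{e_{m+n}}\overline{\psi_{e_{m'+n}}},
\end{equation}
where the $\gamma_n$ are summable, have sum one, and do not depend on $j$. The weak convergence follows.

Fix $K\ge1$, and choose $N'=2^nN$ in $(r/2K,r/K]$. Summing Lemma \ref{dyadic} over dyadic scales gives
$$\|S_N-S_{N'}\|_1\le\eta:=C(N^{-\epsilon}+K^{-\epsilon}).$$
By \eqref{lie} and \eqref{trace2}, the kernels $HA_{N'}$, $\Hp A_{N'}$ and $VA_{N'}$ have trace norm $O(K)$. Derivatives along $\g'$ fall on $w$. Hence $S_{N'}$ is bounded in $W^{1,1}(Y)$, and every subsequence has a further subsequence converging in $L^1$ to some $S$. By weak lower semicontinuity of the norm, $\|S-\delta_{mm'}\|_1\le\eta$. Therefore $\limsup_j\|S_N-\delta_{mm'}\|_1\le2\eta$. Let $K\to\infty$.
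\end{proof}

\section{Thin sets}\label{thin}

This section proves Theorem \ref{sparse}. Decompose
$$L^2(Y)=\mathbb C\oplus\bigoplus\sigma$$
into irreducible representations of $G$ on which each $T_\p$ acts by a scalar $\lambda_\sigma(\p)$. We need two facts about the summands. The first is proved in the appendix.

\begin{lemma}\label{six}
For every $\sigma$ and every unit vector $u_0\in\sigma$,
$$\|R(\kappa)u_0\|_6\lesssim\theta^{-1/6}\log(1/\theta).$$
\end{lemma}

For the second, let $L=\theta^{-1/100}$. Let $\mathcal P$ be the set of our primes with norm in $[L,2L]$, and put $n_0=|\mathcal P|$. The prime ideal theorem in the narrow principal class gives $n_0\gg L/\log L$. Define
$$\mathcal A=\sum_{\p\in\mathcal P}(T_\p+T_{\p^2}).$$
Then $\|\mathcal A\|\lesssim n_0L$. Write $a_\sigma$ for the eigenvalue of $\mathcal A$ on $\sigma$. Call $\sigma$ \emph{low} if all $d$ of its Casimir eigenvalues have absolute value at most $\theta^{-3}$.

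\begin{lemma}\label{few}
There is a $\delta>0$ such that the number of low $\sigma$ with $|a_\sigma|>n_0L^{-\delta}$ is $O(L)$.
\end{lemma}

\begin{proof}
By the Jacquet--Langlands correspondence \cite{jl}, each $\sigma$ comes from a cuspidal representation $\tau$ of $GL_2$ over $F$ with the same Hecke eigenvalues. Each $\tau$ accounts for boundedly many $\sigma$. The central character of $\tau$ is a class group character, so it is trivial at our primes. The representation $\tau$ is unramified where the quaternion algebra splits, and is an unramified twist of the Steinberg representation at the remaining finite places.

There is at least one such remaining place, so $\tau$ is not dihedral. Thus $\Ad\tau$ is a cuspidal representation of $GL_3$ \cite{gj}, with coefficient $\lambda_\sigma(\p)^2-1$ at $\p$. By \cite[Theorem 4.1.2]{ram}, $\Ad\tau$ determines $\tau$ up to a twist. In our family the twist must be a narrow class character, and there are finitely many of these. For low $\sigma$, the analytic conductors of $\tau$ and $\Ad\tau$ are $\theta^{-O(1)}$. So is the number of low $\sigma$, by Weyl's law.

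We use the large sieve of Thorner and Zaman \cite[Theorem 1.1]{tz} in the following weak form. Let $\mathcal S$ be a set of cuspidal representations of $GL_n$ over $F$, with central characters of finite order and analytic conductors at most $Q$. There is a $C=C(n,F)$ such that, for $x\ge Q^C|\mathcal S|$ and $\delta>0$,
\begin{equation}\label{sieve}
\sum_{\tau\in\mathcal S}\Big|\sum_{\mathrm N\mathfrak n\le x}\beta(\mathfrak n)\lambda_\tau(\mathfrak n)\Big|^2\lesssim_\delta x^{1+\delta}\sum_{\mathfrak n}|\beta(\mathfrak n)|^2 .
\end{equation}
Take for $\mathcal S$ either the $\tau$ or the $\Ad\tau$ arising from low $\sigma$. Fix $k$, independent of $\theta$, so large that $x=(2L)^k$ is allowed in \eqref{sieve}.

In both families, $\lambda_\tau(\p^i)$ is a universal monic polynomial of degree $i$ in $\lambda_\tau(\p)$. Hence
$$\Big(\sum_{\p\in\mathcal P}\lambda_\tau(\p)\Big)^k=\sum_{\mathfrak n}\beta(\mathfrak n)\lambda_\tau(\mathfrak n),$$
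where $\mathfrak n$ is a product of $i\le k$ primes of $\mathcal P$ and $\beta$ does not depend on $\tau$. A prime which does not divide $\mathfrak n$ must occur at least twice, or not at all, in each term contributing to $\beta(\mathfrak n)$. So $|\beta(\mathfrak n)|\lesssim n_0^{(k-i)/2}$, and $\sum|\beta(\mathfrak n)|^2\lesssim n_0^k$.

By \eqref{sieve}, the number of $\tau\in\mathcal S$ with $|\sum_\p\lambda_\tau(\p)|>\frac12n_0L^{-\delta}$ is
$$\lesssim L^{k(1+\delta)}\,n_0^{-k}\,L^{2k\delta}\lesssim L^{3k\delta}(\log L)^k .$$
Take $\delta=1/4k$, and add the bounds for the two families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Define
$$\Phi(g)^2=\avg_{h\in\T^2}|\psi(gh)|^2,\qquad \Phi_0(g)^2=\avg_{h\in\T}|\psi(gh)|^2 .$$
Both functions have $L^2$ norm one. For each $\p$, one of the eigenvalues of $T_\p$ and $T_\p^2-1$ on $\psi$ has absolute value at least $\frac12$. These operators have nonnegative kernels and commute with right translations. Minkowski's inequality therefore gives the pointwise bound
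\begin{equation}\label{sub}
\mathcal A\Phi\ge\tfrac12n_0\Phi .
\end{equation}

Put $u_0=1_{E\T}\Phi_0$ and $u=R(\kappa)u_0\ge0$. Averaging over $\T$ shows that $\int_E|\psi|^2\le\|u_0\|_2^2$. Also $\Phi(gh)\gtrsim\Phi_0(g)$ for $h\in\T$. Thus, by \eqref{sub},
\begin{equation}\label{reduce}
\int_E|\psi|^2\lesssim\langle\Phi,u\rangle\le\frac2{n_0}\langle\Phi,\mathcal Au\rangle\le\frac2{n_0}\|\mathcal Au\|_2 .
\end{equation}

We estimate the last norm spectrally. Let $u_\sigma$ be the component of $u$ in $\sigma$.

The squared norm of the constant component of $u$ is at most $|E\T|\lesssim\theta^{2/3}$. By \eqref{kappa}, each Casimir operator sends $u$ to a vector of norm $O(\theta^{-2})$. So the $\sigma$ which are not low satisfy $\sum\|u_\sigma\|_2^2\lesssim\theta^2$. For any single $\sigma$, duality and Lemma \ref{six} give
$$\|u_\sigma\|_2\lesssim\theta^{-1/6}\log(1/\theta)\,\|u_0\|_{6/5}\lesssim\theta^{-1/6}\log(1/\theta)\,|E\T|^{1/3}\lesssim\theta^{1/20}.$$
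We apply this bound to the $O(L)$ representations counted in Lemma \ref{few}, and use $|a_\sigma|\le n_0L^{-\delta}$ for the other low ones. The result is
$$n_0^{-2}\|\mathcal Au\|_2^2\lesssim L^{-2\delta}+L^2\big(\theta^{2/3}+\theta^2+L\theta^{1/10}\big)\lesssim\theta^{2\epsilon}.$$
The theorem now follows from \eqref{reduce}.
\end{proof}

\section{The plane}\label{plane}

Write $\hat b=(\cos b,\sin b)$. Let $\Psi$ be a random distribution on the circle whose law is invariant under multiplication by $e^{ix\cdot\hat b}$, for every $x\in\R^2$. Let $\I$ be the invariant $\sigma$-field of this action. For smooth $\alpha$ put
$$f_\alpha(x)=\Psi(\alpha e^{ix\cdot\hat b}),\qquad f=f_1.$$
These are stationary solutions of $\Delta f+f=0$. Expectations of fields are taken at $x=0$.

\begin{thm}\label{wick}
Suppose that $f$ is real. Suppose also that there is a non-random measure $\varrho$ on the circle, with bounded density, such that
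$$\E\big[|f_\alpha|^2\,\big|\,\I\big]=\int|\alpha|^2d\varrho$$
for all smooth $\alpha$. Then $f$ has a finite fourth moment, $\E f=\E f^3=0$, and $\E f^4=3(\E f^2)^2$.
\end{thm}

\begin{proof}
We begin with two upper bounds, in which $|\alpha|,|\beta|\le1$.

Suppose that $\alpha$ and $\beta$ are supported in arcs of length $O(\theta)$, at distance $\asymp\theta$ from each other, inside a common arc of length at most one. We claim that
\begin{equation}\label{bil}
\E|f_\alpha f_\beta|^2\lesssim\theta^2 .
\end{equation}
Rotate so that the arcs lie within $O(\theta)$ of $(1,0)$. Let $\chi_R(x)=\chi(x_1/R,x_2/\theta R)$, where $\chi$ is a nonzero Schwartz function with compactly supported Fourier transform. For large $R$, the Fourier transforms of $\chi_Rf_\alpha$ and $\chi_Rf_\beta$ are supported within $O(1/R)$ of two arcs whose normals make an angle $\asymp\theta$. One of these supports meets any reflected translate of the other in area $O(1/\theta R^2)$. By Plancherel and Cauchy--Schwarz,
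$$\int|\chi_R|^4|f_\alpha f_\beta|^2\lesssim\frac1{\theta R^2}\int|\chi_Rf_\alpha|^2\int|\chi_Rf_\beta|^2 .$$
Divide by $\theta R^2$ and let $R\to\infty$. The ergodic theorem, applied after truncation on the left side, gives \eqref{bil}.

Next, suppose that $\alpha$ is supported in an arc of length $\theta\le1$. We claim that
\begin{equation}\label{four}
\E|f_\alpha|^4\lesssim\theta^2 .
\end{equation}
By the ergodic theorem, in $L^1$ we have
$$|f_\alpha|^2=\int|\alpha|^2d\varrho+\sum_{\vartheta\lesssim\theta}\Delta_\vartheta|f_\alpha|^2,$$
where $\vartheta$ is dyadic and $\Delta_\vartheta$ is a smooth Fourier cutoff to $|\zeta|\asymp\vartheta$. Split $\alpha=\sum\alpha_i$ on arcs whose length is a small multiple of $\vartheta$. Only $O(\theta/\vartheta)$ products $f_{\alpha_i}\overline{f_{\alpha_k}}$ contribute to $\Delta_\vartheta|f_\alpha|^2$, and each of them satisfies \eqref{bil} at scale $\vartheta$. Their spectra have bounded overlap, since a chord of a short arc is determined by its vector. Hence $\E\big|\Delta_\vartheta|f_\alpha|^2\big|^2\lesssim\theta\vartheta$. Summing the $L^2$ norms over $\vartheta$ proves \eqref{four}. In particular, every $f_\alpha$ has a finite fourth moment.

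Let $\nu$ be the spectral measure of the stationary field $f^2$. It is supported in $|\zeta|\le2$ and has total mass $\E f^4$. Since $\E[f^2|\I]$ is constant,
$$\nu(\{0\})=(\E f^2)^2.$$

Take a smooth partition of unity $\{\alpha_i\}$ on arcs of length $\theta$. The part of $f^2$ with spectrum on $|\zeta|=2$ comes from the $O(1/\theta)$ products $f_{\alpha_i}f_{\alpha_k}$ whose arcs meet. Their spectra have bounded overlap. By \eqref{four}, $\nu(\{|\zeta|=2\})\lesssim\theta$ for every $\theta$. So this mass is zero.

A point with $0<|\zeta|<2$ is a sum $\xi+\eta$ of two unit vectors in exactly one way up to order, and addition is a diffeomorphism near $(\xi,\eta)$. Let $\alpha$ and $\beta$ be supported close to $\xi$ and $\eta$. Then $2f_\alpha f_\beta$ is obtained from $f^2$ by the Fourier multiplier $\mathfrak m$ defined by $\mathfrak m(\xi'+\eta')=\alpha(\xi')\beta(\eta')$. Thus
$$\int|\mathfrak m|^2d\nu=4\,\E|f_\alpha(0)|^2|f_\beta(0)|^2 .$$
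Replacing $\beta$ by $\beta e^{iy\cdot\hat b}$ does not change $|\mathfrak m|$, but it replaces $f_\beta(0)$ by $f_\beta(y)$. Average over $y$ in a large ball. The $L^2$ ergodic theorem gives
$$\int|\mathfrak m|^2d\nu=4\int|\alpha|^2d\varrho\int|\beta|^2d\varrho .$$
It follows that $\nu=2\,\varrho*\varrho$ on $0<|\zeta|<2$.

The measure $\varrho*\varrho$ is absolutely continuous and has mass $(\E f^2)^2$. Adding the atom at zero gives $\E f^4=3(\E f^2)^2$. The spectral measure of $f$ lives on the unit circle, to which $\nu$ gives no mass. So $f$ is orthogonal to $f^2$, and also to the constants.
\end{proof}

\section{Surfaces and their products}\label{apps}

Let $\phi_j$ be as in Theorem \ref{tv}. It suffices to prove each assertion along a subsequence of an arbitrary subsequence.

Let $w_0$ be the spherical vector of $\pi'$ for which $1\otimes w_0$ corresponds to $\phi$. Let $w_1,\dots,w_{2d-2}$ be the vectors $\sqrt{2/\lambda_i}\,H^{(i)}w_0$ and $\sqrt{2/\lambda_i}\,\Hp^{(i)}w_0$ for $2\le i\le d$, where the superscript indicates the $i$th factor. Here $\lambda_i>0$, since $\Gamma$ is irreducible. The $w_k$ are orthonormal. Their derivatives are uniformly bounded, because their rotation weights and Casimir eigenvalues are bounded. Write $\psi^k_v$ for the function corresponding to $v\otimes w_k$.

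For $g$ uniform in $Y$, the variables $\psi^k_{e_n}(g)$ are orthonormal. Along a subsequence they converge jointly in law. The limits are the Fourier coefficients of random distributions $\Psi^k$, with $\E|\Psi^k(v)|^2\le\|v\|^2$. By approximation in $L^2$, the variables $\psi^k_v(g)$ converge jointly to the $\Psi^k(v)$ for all smooth $v$.

For $x\in\R^2$ put $h_x=\exp((x_1H+x_2\Hp)/r)$. By \eqref{lie},
\begin{equation}\label{flat}
\pi(h_x)v\to e^{ix\cdot\hat b}v\quad\text{in }L^2(S^1).
\end{equation}
Since $gh_x$ is again uniform, the joint law of the $\Psi^k$ is invariant under multiplication by $e^{ix\cdot\hat b}$. Let $\I$ be the invariant $\sigma$-field.

Let $w$ be a fixed unit linear combination of the $w_k$, and let $\Psi$ be the corresponding combination of the $\Psi^k$. Let $\chi$ be the Schwartz function on $\R^2$ with Fourier transform $\omega(|\zeta|)$. It has integral one. By \eqref{series}, $S_N(g)$ converges in law to
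$$N^{-2}\int\chi(x/N)\,\Psi(e_me^{ix\cdot\hat b})\,\overline{\Psi(e_{m'}e^{ix\cdot\hat b})}\,dx .$$
By Theorem \ref{micro} and Fatou's lemma, this average tends to $\delta_{mm'}$ in $L^1$ as $N\to\infty$. The ergodic theorem, polarization in $w$, and density now give
\begin{equation}\label{cov}
\E\big[\Psi^k(v)\overline{\Psi^l(\tilde v)}\,\big|\,\I\big]=\delta_{kl}\langle v,\tilde v\rangle .
\end{equation}

This has two consequences. First, second moments are preserved in the limit. So for each $v$ and $k$, the variables $|\psi^k_v(g)|^2$ are uniformly integrable.

Second, suppose that $\sum_k\Psi^k(v_k)$ is real, with the $v_k$ smooth. By \eqref{cov}, Theorem \ref{wick} applies to $\sum_kv_k\Psi^k$, with $d\varrho=\sum_k|v_k|^2\,db/2\pi$. So this variable has the first four moments of a centered Gaussian. By polarization, any finite family of such real variables has the same mixed moments up to order four as a Gaussian family with the same covariance.

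\begin{proof}[Proof of Theorem \ref{moments}]
We have $\phi=\psi^0_1$, so $\phi(X)^2$ is uniformly integrable. By \eqref{flat}, the rescaled fields converge to the real field $f(x)=\Psi^0(e^{ix\cdot\hat b})$. By \eqref{cov}, its covariance is
$$\int e^{i(x-y)\cdot\hat b}\,\frac{db}{2\pi}=J_0(|x-y|).$$
The statement about moments is the second consequence above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
Let $\mathsf A_\delta$ denote averaging over balls of radius $\delta$. For fixed $R$, \eqref{flat} shows that $\mathsf A_{R/r}\phi^2(X)$ converges in law to $\avg_{|x|\le R}f(x)^2$. These averages inherit uniform integrability from $\phi^2$. Hence
$$\|\mathsf A_{R/r}\phi^2-1\|_1\to\E\Big|\avg_{|x|\le R}f(x)^2-1\Big|.$$
The right side tends to zero as $R\to\infty$, by \eqref{cov} and the ergodic theorem. The kernels of $\mathsf A_{\delta_j}$ and $\mathsf A_{\delta_j}\mathsf A_{R/r}$ differ by $O(R/r\delta_j)$ in $L^1$. Therefore
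$$\|\mathsf A_{\delta_j}\phi^2-1\|_1\le\|\mathsf A_{R/r}\phi^2-1\|_1+O(R/r\delta_j).$$
Let $j\to\infty$, and then let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tv}]
Passing to a finite torsion-free cover does not change the law of $\phi(X)$, so \eqref{meckes} is available even if $M$ is an orbifold. Multiply the metric of the $i$th factor by $\lambda_i$. Normalized volume is unchanged, and $\phi$ now has eigenvalue $-d$. The squared norm of its gradient is $\frac12\sum_{k=1}^{2d}\xi_k^2$, where the $\xi_k$ are the real functions
$$\sqrt{2/\lambda_i}\,H^{(i)}\phi,\qquad\sqrt{2/\lambda_i}\,\Hp^{(i)}\phi\qquad(1\le i\le d).$$

By \eqref{lie}, the $\xi_k$ converge jointly in law to
$$\Psi^0(i\sqrt2\cos b),\quad\Psi^0(i\sqrt2\sin b),\quad\Psi^1(1),\ \dots,\ \Psi^{2d-2}(1),$$
and their squares are uniformly integrable. Call the limits $\xi_k^\infty$. Up to order four, they have the moments of $2d$ independent standard Gaussians. So $\frac12\sum(\xi_k^\infty)^2$ has mean $d$ and variance $d$. By \eqref{meckes},
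$$\limsup_jd_{TV}(\phi_j(X),Z)\le\frac2d\,\E\Big|\frac12\sum_k(\xi^\infty_k)^2-d\Big|\le\frac2{\sqrt d}.\qedhere$$
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{six}. We use the following estimate of Koch, Tataru and Zworski \cite{ktz}; see also \cite[Theorem 10.10]{zw}. Let $p$ be a real symbol on $T^*\R^2$. Suppose that, over a compact set in phase space, the curves $\{p=0\}$ in the fibers are regular and have nonzero curvature. If $v$ is microlocalized in that set, then
\begin{equation}\label{ktz}
\|v\|_6\lesssim h^{-1/6}\big(\|v\|_2+h^{-1}\|p(x,hD)v\|_2\big).
\end{equation}

Put $u=R(\kappa)u_0$ and $U_\pm=\Hp\mp V$. Then $[H,U_\pm]=\pm U_\pm$ and $[U_+,U_-]=2H$. The Casimir operator
$$\Omega=H^2+H+U_-U_+$$
of $G_1$ acts on $\sigma$ by a real scalar $c$. Set
$$\tau=\max(1,|c|^{1/2}),\qquad\gamma=\min\big(1,(\theta\tau)^{-2}\big).$$
Below, $\D$ denotes any fixed monomial in $H$ and $\g'$. By \eqref{kappa} and the identity $cu=\Omega u$, we have $\|\D u\|_2\lesssim\gamma$.

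Let $U=-iU_+$. A function of $U$ with integrable Fourier transform is a weighted average of translations along horocycles. It is therefore bounded on every $L^p$ and preserves $\sigma$. Fix $\chi_0\in C_c^\infty(\R)$ equal to one near zero, and put $\chi_1(x)=\chi_0(x)-\chi_0(2x)$. Write
$$u=\chi_0(U/\theta)u+\sum_{\theta<\xi\le\xi_0}\chi_1(U/\xi)u+\big(1-\chi_0(U/\xi_0)\big)u,$$
where $\xi$ runs over the numbers $2^n\theta$ and $\xi_0\asymp\theta^{-2}$. There are $O(\log(1/\theta))$ terms, so it is enough to bound each by $O(\theta^{-1/6})$ in $L^6$. Translation by $\exp(sH)$ preserves $L^p$ norms and rescales $U_\pm$ by $e^{\pm s}$.

By \eqref{kappa} and Sobolev's inequality, $\|U^nu\|_\infty\lesssim_n\theta^{-n-C}$ with $C$ independent of $n$. The last term is therefore $O(\xi_0^{-n}\theta^{-n-C})$ in $L^\infty$, which is $O(1)$ for $n$ large.

A translate of the first term has the form $\chi_0(U)\tilde u$, where every monomial in $H$, $U_-$ and $\g'$ sends $\tilde u$ to a bounded vector in $L^2$. Write $\chi_0(U)$ as a Schwartz average of the translations $R(\exp xU_+)$. Commuting a derivative past such a translation introduces coefficients that are polynomial in $x$. Order the resulting monomials with the powers of $U_+$ on the left, and integrate these by parts in $x$. This shows that all derivatives of $\chi_0(U)\tilde u$ are bounded in $L^2$. So the first term is $O(1)$ in $L^\infty$.

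A translate of a middle term has the form $v=\chi_1(U/\tau)R(a)u$, with $a\in\exp(\R H)$. Consider finite linear combinations, with bounded coefficients, of the functions $\chi(U/\tau)R(a)\D u$ with $\chi\in C_c^\infty(\R\setminus\{0\})$. They have $L^2$ norm $O(\gamma)$. This class is preserved by $H$, by $\g'$ and by $\tau^{-1}U_+$. It is also preserved by $\tau^{-1}U_-$. Indeed, each member can be written as $\tau^{-1}U_+v_1$ with $v_1$ in the class, and $U_-U_+=c-H^2-H$. Thus every monomial in $H$, $\g'$ and $\tau^{-1}U_\pm$ sends $v$ to a vector of norm $O(\gamma)$. If $\tau$ is bounded, Sobolev's inequality finishes the proof.

Otherwise put $h=1/\tau$. Cover $Y$ by finitely many charts
$$g_0\exp(yU_-)\exp(xU_+)\exp(sH)g',\qquad g'\in G'.$$
In these coordinates $H=\partial_s$, $U_+=e^s\partial_x$, and
$$\Omega=\partial_x\partial_y+x^2\partial_x^2+2x\partial_x(\partial_s+1)+\partial_s^2+\partial_s .$$
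Fix $(s,g')$, and let $v^\flat$ be the restriction of $v$ times a smooth cutoff in $(x,y)$. By Sobolev's inequality in $(s,g')$, both
$$v^\flat\qquad\text{and}\qquad h^{-1}\big(h^2\partial_x\partial_y+h^2x^2\partial_x^2-h^2c\big)v^\flat$$
have $L^2(dx\,dy)$ norm $O(\gamma)$, uniformly in $(s,g')$. The same is true of all their derivatives in $h\partial_x$ and $h\partial_y$.

Let $(\zeta,\eta)$ be the semiclassical frequencies dual to $(x,y)$. The symbol of the operator above is $-\zeta\eta-x^2\zeta^2\mp1$. Because of the factor $\chi_1(U/\tau)$, the function $v^\flat$ is localized to $|\zeta|\asymp1$, up to $O(h^\infty\gamma)$. There the symbol is elliptic for large $|\eta|$. So the part of $v^\flat$ with large $|\eta|$ is $O(h\gamma)$ in semiclassical $H^1$, and hence $O(\gamma)$ in $L^6$.

The rest of $v^\flat$ is compactly microlocalized. The characteristic curves $\eta=\mp1/\zeta-x^2\zeta$ have nonzero curvature, so \eqref{ktz} applies. Integrating in $(s,g')$, we obtain
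$$\|v\|_6\lesssim\gamma\,\tau^{1/6}\le\theta^{-1/6}.$$
This proves Lemma \ref{six}.

\end{document}
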